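# Harmonic maps and coarse embeddings between symmetric spaces of equal rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Schoen–Li–Wang conjecture in every rank for irreducible domains. Every quasi-isometric embedding, and even every coarse embedding, of an irreducible symmetric space of noncompact type into one of the same rank is within bounded distance of a unique harmonic map. We also determine exactly the targets for which irreducibility can be dropped: they are the products of rank one spaces. In particular the statement fails for $\mathbb H^2\times\mathbb H^2\to \mathrm{SL}_3(\mathbb R)/\mathrm{SO}(3)$.

## 1. Introduction

Throughout, $X$ and $Y$ are symmetric spaces of noncompact type, with arbitrary scalings of their irreducible factors.

Schoen, and then Li and Wang [LW], conjectured that in rank one every quasi-isometric embedding $X\to Y$ is within bounded distance of a unique harmonic map. We consider the same question when $X$ and $Y$ have equal but arbitrary rank. It is a basic case of Gromov's problem of deciding which maps are within bounded distance of harmonic maps (see [RS, §1]).

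### Previous results

In rank one, uniqueness is proved in [LW]. Existence is due to Markovic [M] for $\mathbb H^2$, to Lemm–Markovic [LM] for $\mathbb H^n$, and to Benoist–Hulin [BH1] in general. Benoist and Hulin [BH2] extended the theorem to coarse embeddings between pinched Hadamard manifolds. The further extensions of Sidler–Wenger [SW] and Tošić [T] still require a hyperbolic target.

Riestenberg and Smillie [RS] proved existence and uniqueness for higher rank targets under a hypothesis on the map, which they call *stability*. They verified it in rank one, for cocompactly equivariant maps with Zariski dense holonomy, and for certain uniformly regular embeddings of hyperbolic domains.

For domains of higher rank, rigidity theorems supply a harmonic map in some cases. They apply to quasi-isometries (Kleiner–Leeb [KL]) and to quasi-isometric embeddings between certain pairs of equal rank (Fisher–Whyte [FW], Nguyen [N]). But Fisher and Whyte showed that rigidity fails in general. For example, $\mathrm{SL}_{r+1}(\mathbb R)/\mathrm{SO}(r+1)$ embeds quasi-isometrically, but not totally geodesically, in $\mathrm{Sp}_{2r}(\mathbb R)/\mathrm U(r)$ for $r\ge2$. To my knowledge the problem was open for such non-rigid pairs, and for coarse embeddings it was open even for the rigid pairs of higher rank.

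### New results

Following [BST], call $f:X\to Y$ *regular* if there is a constant $c$ such that $d(f(x),f(x'))\le c\,d(x,x')+c$ and the preimage of each unit ball can be covered by $c$ unit balls. Coarse embeddings, and hence quasi-isometric embeddings, are regular. So is any map within bounded distance of a regular map.

Let $w(X)$ be the number of walls of $X$, that is, of distinct kernels of restricted roots.

**Theorem A.** *Suppose that $\operatorname{rank}X=\operatorname{rank}Y$, and that either $X$ is irreducible or $w(Y)\le w(X)$. Then every regular map $X\to Y$ is within bounded distance of a unique harmonic map.*

The condition $w(Y)\le w(X)$ holds if $X$ and $Y$ have the same Weyl group, or if $Y$ is a product of rank one spaces.

**Theorem B.** *Suppose that $Y$ has rank $r$ and is not a product of rank one spaces. Let $X$ be a product of $r$ hyperbolic planes, of any curvatures. Then some quasi-isometric embedding $X\to Y$ is not within bounded distance of any harmonic map.*

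Thus, for a given $Y$, the Schoen–Li–Wang statement holds for all $X$ of the same rank if and only if $Y$ is a product of rank one spaces. We do not classify all individual pairs with $X$ reducible. The equal rank hypothesis cannot be dropped, even when both spaces are irreducible (Remark 7.1).

The proof also yields a new obstruction to coarse embeddings.

**Theorem C.** *Let $X,Y$ have arbitrary ranks and Cartan subspaces $\mathfrak a,\mathfrak a'$. If there is a regular map $X\to Y$, then there is an injective linear map $T:\mathfrak a\to\mathfrak a'$ such that every positive root of $X$ is a positive multiple of $\beta\circ T$ for some positive root $\beta$ of $Y$. In particular $\operatorname{rank}X\le\operatorname{rank}Y$ and $w(X)\le w(Y)$.*

The rank inequality was known for coarse embeddings (Bensaid [B]). The embedding of wall patterns was known for quasi-isometric embeddings in equal rank [FW]. Theorem C shows, for instance, that $\mathrm{SL}_3(\mathbb R)/\mathrm{SO}(3)$ does not coarsely embed in any $\mathbb H^p\times\mathbb H^q$.

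### Method

We use the key idea of [BH2]. One solves the Dirichlet problem on a large ball and looks at a point $x$ where the solution is farthest from $f$. Subharmonicity, integrated against harmonic measure on a sphere of fixed radius about $x$, forces $f$ to have almost no drift away from the solution. In negative curvature, angle estimates make this impossible.

In higher rank there are no such angle estimates, and we control the drift by ergodic theory. An invariant measure on a compact space of regular maps defines a linear map $T$ between Cartan subspaces. We show that $T$ matches positive roots (§3), and deduce that the mean drift is positive (§4). Amenability makes this uniform (§5), which gives stability in the sense of [RS]. In §6 we run the Benoist–Hulin argument, in the nonpositively curved form found in [RS].

## 2. Preliminaries

Use Iwasawa decompositions to identify $X$ and $Y$ with solvable groups $S=NA$ and $S'=N'A'$ carrying left-invariant metrics. Primes refer to $Y$. Write $|g|=d(1,g)$.

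Let $\Sigma\subset\mathfrak a^*$ be the restricted root system, with positive roots $\Sigma^+$, root spaces $\mathfrak g_\alpha$ and closed positive chamber $C\subset \mathfrak a$. Define $\pi:S\to\mathfrak a$ and $\rho\in\mathfrak a$ by
$$\pi(n\exp v)=v,\qquad \langle\rho,v\rangle=\sum_{\alpha\in\Sigma^+}(\dim\mathfrak g_\alpha)\,\alpha(v).$$
We use the following standard facts, for both spaces.

**(S1)** The map $\pi$ is a $1$-Lipschitz homomorphism with kernel $N=[S,S]$, and $\Delta\pi=-\rho$. The vector $\rho$ lies in the interior of $C$.

**(S2)** For $g=\exp(Z)\exp(v)$ with $Z\in\mathfrak n$ and $v\in\mathfrak a$, the quantities $1+|g|$ and $1+\|v\|+\log(1+\|Z\|)$ are comparable up to a multiplicative constant.

**(S3)** For a unit vector $\xi\in C'$, the function $b_\xi=-\langle\xi,\pi'\rangle$ is a Busemann function of $Y$. Every Busemann function has this form, up to an isometry and an additive constant. Busemann functions are smooth, convex and $1$-Lipschitz, with uniformly bounded Hessians.

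**(S4)** There are $a,c_X>0$ such that $d_x=d(x,\cdot)$ satisfies $\Delta d_x\ge a$ weakly and $\Delta\sqrt{1+d_x^2}\le c_X$.

We also use the following facts about maps from $X$ to $Y$.

**(H1)** A map satisfying $d(f(x),f(x'))\le c\,d(x,x')+c$ is within bounded distance of a smooth map with bounded first and second covariant derivatives [BH2, Proposition 2.4].

**(H2)** Smooth boundary values on a ball of $X$ extend to a harmonic map that is smooth on the closed ball ([Ha]; see [BH2, §3.3]).

**(H3)** A harmonic map $h$ pulls back convex functions to subharmonic functions, and $\Delta\, d(p,h)^2\ge2|dh|^2$ for every $p\in Y$. Bochner's formula and the mean value inequality give $|dh|^2(z)\le c\int_{B(z,1)}|dh|^2$, with $c=c(X)$.

**(H4)** A harmonic map satisfies $|dh|(z)\le c\operatorname{diam}h(B(z,1))$, with $c=c(X)$ [Ch]. Hence, by elliptic regularity, a locally bounded sequence of harmonic maps has a subsequence converging locally uniformly to a harmonic map.

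Let $\sigma_{x,\ell}$ be the harmonic measure of $B(x,\ell)$ seen from $x$. If $\Delta u\ge\delta>0$ on $X$, then $u-(\delta/c_X)\sqrt{1+d_x^2}$ is subharmonic. Therefore
$$\int u\,d\sigma_{x,\ell}-u(x)\ \ge\ \delta(\ell-1)/c_X. \tag{2.1}$$
In particular such a function $u$ is not bounded above.

## 3. Invariant measures and roots

In this section the ranks are arbitrary. Fix $L,M>0$. Let $\mathcal F$ be the set of $L$-Lipschitz maps $X\to Y$ for which the preimage of every open unit ball has volume at most $M$. This set is invariant under isometries of $X$ and of $Y$. By Fatou's lemma it is closed under locally uniform limits. By (H1), every regular map is within bounded distance of an element of $\mathcal F$, for suitable $L,M$. We assume $\mathcal F\neq\emptyset$.

The space $\Omega=\{\omega\in\mathcal F:\omega(1)=1\}$ is compact and metrizable. The group $S$ acts on it continuously on the right by
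$$(\omega\cdot g)(x)=\omega(g)^{-1}\omega(gx).$$
This way of turning embeddings into a dynamical system goes back to Gromov and Shalom [Sh].

Since $S$ is amenable, invariant probability measures on $\Omega$ exist. For such a measure $\nu$, the identity $\omega(gg')=\omega(g)\,(\omega\cdot g)(g')$ shows that $g\mapsto\int\pi'(\omega(g))\,d\nu$ is a continuous homomorphism. So there is a linear map $T=T_\nu:\mathfrak a\to\mathfrak a'$ with
$$\int\pi'(\omega(g))\,d\nu(\omega)=T\pi(g). \tag{3.1}$$
In §§3–4 we assume that $\nu$ is ergodic, that is, an extreme point of the set of invariant probability measures.

**Lemma 3.1.** *For almost every $\omega$, we have $\pi'(\omega(\exp v))=Tv+o(\|v\|)$ as $v\to\infty$ in $\mathfrak a$.*

*Proof.* Fix $v$. By Birkhoff's theorem, the limits of $\pi'(\omega(\exp kv))/k$ as $k\to+\infty$ and as $k\to-\infty$ exist and agree almost everywhere. Their common value $\Lambda(\omega)$ has integral $Tv$.

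Let $g$ belong to $A$ or to some $\exp\mathfrak g_\alpha$ with $\alpha\in\Sigma^+$. Then $d(g\exp kv,\exp kv)$ stays bounded in at least one of the two time directions. Hence $\Lambda(\omega\cdot g)=\Lambda(\omega)$ almost everywhere. These elements generate $S$, so $\Lambda=Tv$ almost everywhere.

Apply this to a countable dense set of unit vectors $v$, and use that $\pi'\circ\omega\circ\exp$ is Lipschitz. ∎

The next lemma is a multiparameter version of Kaimanovich's regularity criterion [K].

**Lemma 3.2.** *Let $\gamma:\mathfrak a\to S'$ be Lipschitz, with $\pi'(\gamma(v))=Tv+o(\|v\|)$. Then there is $\phi\in N'$, depending in a Borel way on $\gamma$, such that $d(\gamma(v),\phi\exp Tv)=o(\|v\|)$.*

*Proof.* Call a map $\eta:\mathfrak a\to S'$ *small* if for every $\varepsilon>0$ there is $c_\varepsilon$ with $|\eta(v)|\le\varepsilon\|v\|+c_\varepsilon$. Products and inverses of small maps are small.

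List the positive roots $\beta_1,\dots,\beta_n$ of $Y$ by nondecreasing height, and put $N_k=\exp\bigoplus_{j\ge k}\mathfrak g'_{\beta_j}$. These subgroups are normal in $S'$, and $N_k/N_{k+1}$ is the additive group $\mathfrak g'_{\beta_k}$. We construct by induction $\phi_k\in N'$ and a small map $\eta_k$ such that
$$\phi_k^{-1}\gamma(v)\equiv\exp(Tv)\,\eta_k(v)\pmod{N_k}.$$
For $k=1$ take $\phi_1=1$ and $\eta_1(v)=\exp(\pi'(\gamma(v))-Tv)$. The case $k=n+1$ is the lemma.

Given $\phi_k$ and $\eta_k$, put $\lambda=\beta_k\circ T$ and define $z(v)\in\mathfrak g'_{\beta_k}$ by
$$\phi_k^{-1}\gamma(v)\equiv\exp(z(v))\exp(Tv)\,\eta_k(v)\pmod{N_{k+1}}.$$
Modulo $N_{k+1}$ we then have
$$\eta_k(v)\,\gamma(v)^{-1}\gamma(v')\,\eta_k(v')^{-1}\exp T(v-v')\equiv\exp\big(e^{-\lambda(v)}(z(v')-z(v))\big).$$
For $\|v-v'\|\le1$, the left side lies in $N_k$ and has norm at most $\varepsilon\|v\|+c_\varepsilon$. By (S2), for every $\varepsilon>0$ and a new constant $c_\varepsilon$,
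$$\|z(v')-z(v)\|\le c_\varepsilon e^{\lambda(v)+\varepsilon\|v\|}\qquad\text{if }\|v-v'\|\le1. \tag{3.2}$$

We claim that there is $z_\infty\in\mathfrak g'_{\beta_k}$ such that, for every $\varepsilon>0$,
$$\|z(v)-z_\infty\|\le c'_\varepsilon e^{\lambda(v)+\varepsilon\|v\|}. \tag{3.3}$$
If $\lambda=0$, take $z_\infty=z(0)$ and sum (3.2) along the segment from $0$ to $v$. Otherwise fix a unit vector $u$ with $\lambda(u)<0$, and take $\varepsilon<|\lambda(u)|$. By (3.2), the sequence $z(v+ju)$ converges as $j\to\infty$, and its limit $z_\infty$ does not depend on $v$. Summing the geometric series gives (3.3).

Now set $\phi_{k+1}=\phi_k\exp z_\infty$ and $\eta_{k+1}(v)=\exp\big(e^{-\lambda(v)}(z(v)-z_\infty)\big)\eta_k(v)$. The latter is small by (3.3) and (S2). The construction uses only continuous operations and pointwise limits, so it is Borel. ∎

We obtain a Borel map $\phi:\Omega\to N'$ such that, for almost every $\omega$,
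$$E(\omega,v):=d\big(\omega(\exp v),\phi(\omega)\exp Tv\big)=o(\|v\|).$$
Define
$$m(\omega,g)=\phi(\omega)^{-1}\,\omega(g)\,\phi(\omega\cdot g).$$
Then $m(\omega,gg')=m(\omega,g)\,m(\omega\cdot g,g')$. Since $\omega(n\exp v)=\omega(n)\,(\omega\cdot n)(\exp v)$, the triangle inequality gives
$$|\exp(-Tv)\,m(\omega,n)\exp(Tv)|\le E(\omega,v)+E(\omega\cdot n,v)+L\,|\exp(-v)\,n\exp v|. \tag{3.4}$$

The following is a resonance statement, in the spirit of [BRW].

**Proposition 3.3.** *Let $\alpha\in\Sigma^+$, let $Z\in\mathfrak g_\alpha\setminus\{0\}$, and put $n_s=\exp(sZ)$.*

*(a) For every $s$ and almost every $\omega$, we have $m(\omega,n_s)\in\exp\big(\bigoplus\mathfrak g'_\beta\big)A'$. The sum is over the positive roots $\beta$ of $Y$ with $\beta\circ T\in\mathbb R_{\ge0}\,\alpha$.*

*(b) For some $s$, the set of $\omega$ for which $m(\omega,n_s)$ centralizes $\exp(T\mathfrak a)$ has measure less than $1/2$.*

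*(c) There is a positive root $\beta$ of $Y$ with $\beta\circ T\in\mathbb R_{>0}\,\alpha$.*

*Proof.* (a) Write $m(\omega,n_s)=\exp(\sum_\beta Z_\beta)\exp u$ with $Z_\beta\in\mathfrak g'_\beta$ and $u\in\mathfrak a'$. If $\alpha(v)\ge0$, then (3.4) applied to $tv$ gives
$$\Big|\exp\Big(\sum_\beta e^{-t\beta(Tv)}Z_\beta\Big)\exp u\Big|=o(t)\qquad(t\to+\infty).$$
By (S2), $Z_\beta\ne0$ forces $\beta(Tv)\ge0$. A linear form that is nonnegative on the half-space $\{\alpha\ge0\}$ is a nonnegative multiple of $\alpha$.

(b) Suppose not. Choose $\kappa>0$ such that balls of radius $R$ in $Y$ can be covered by $O(e^{\kappa R})$ open unit balls. Fix $0<\varepsilon<1/(4\kappa)$, and fix $v$ with $\alpha(v)=1$. For large $t$, the set
$$\Omega_t=\{\omega:\ |\phi(\omega)|\le\varepsilon t,\ E(\omega,tv)\le\varepsilon t\}$$
has measure at least $7/8$.

Let $s\in[0,e^t]$ be an integer. With probability at least $1/4$, both $\omega$ and $\omega\cdot n_s$ lie in $\Omega_t$ and $m(\omega,n_s)$ centralizes $\exp(T\mathfrak a)$. The element $\exp(-tv)\,n_s\exp(tv)=n_{se^{-t}}$ is bounded. So on this event (3.4) gives $|m(\omega,n_s)|\le2\varepsilon t+O(1)$, and hence
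$$|\omega(n_s)|\le4\varepsilon t+O(1).$$
By averaging, some $\omega$ satisfies this bound for at least $e^t/4$ integers $s$.

The points $n_s$, $s\in\mathbb Z$, form a discrete subgroup, so they are the centres of disjoint balls of a fixed radius. Thus the preimage under $\omega$ of a ball of radius $4\varepsilon t+O(1)$ has volume at least a constant times $e^t$. But $\omega\in\mathcal F$, so this volume is $O(e^{4\kappa\varepsilon t})$. For large $t$ this is a contradiction.

(c) Otherwise only roots with $\beta\circ T=0$ occur in (a). Then, for every $s$, the element $m(\omega,n_s)$ centralizes $\exp(T\mathfrak a)$ almost surely. This contradicts (b). ∎

**Proof of Theorem C.** Choose $L,M$ with $\mathcal F\ne\emptyset$, choose an ergodic $\nu$, and apply Proposition 3.3(c). The roots of $X$ span $\mathfrak a^*$, so $T$ is injective. ∎

## 4. The mean drift is positive

Assume now that $X$ and $Y$ have the same rank $r$.

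**Proposition 4.1.** *Under the hypotheses of Theorem A, we have $\langle T\rho,\xi\rangle>0$ for all $\xi\in C'\setminus\{0\}$.*

The map $T$ is an isomorphism, and in this section we use it to identify $\mathfrak a$ with $\mathfrak a'$. This space and its dual then carry two inner products, one from $X$ and one from $Y$. **Lengths and angles refer to $Y$** unless stated otherwise. Every positive root of $X$ is a positive multiple of a positive root of $Y$. In particular $C'\subset C$.

We first exclude one configuration. The commutator argument is familiar from Moufang polygons [TW].

**Lemma 4.2.** *Suppose that $\Sigma$ has type $A$, $D$ or $E$, and that $\alpha,\alpha',\alpha+\alpha'\in\Sigma^+$. Then the angle between $\alpha$ and $\alpha'$ is not $135^\circ$.*

*Proof.* Suppose it is. The roots of $Y$ in the plane spanned by $\alpha,\alpha'$ then form a system of type $B_2$ or $BC_2$. Let $R_1,\dots,R_5$ be consecutive root rays, with $\alpha\in R_1$, $\alpha'\in R_4$ and $R_5=-R_1$. In the isometry group of $Y$, put
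$$U_i=\exp\bigoplus_{\beta\in\Sigma'\cap R_i}\mathfrak g'_\beta .$$
The root $\alpha+\alpha'$ lies on $R_2$ or $R_3$. After exchanging $\alpha$ and $\alpha'$ if necessary, it lies on $R_3$.

By Proposition 3.3(b), we can choose $x\in\exp\mathfrak g_\alpha$ and $y\in\exp\mathfrak g_{\alpha'}$ such that, with positive probability, neither $m(\omega,x)$ nor $m(\omega\cdot x,y)$ lies in $A'$. Neither $2\alpha+\alpha'$ nor $\alpha+2\alpha'$ is a root of $X$, so $xy=zyx$ with $z\in\exp\mathfrak g_{\alpha+\alpha'}$.

Apply $m(\omega,\cdot)$ to this relation, use Proposition 3.3(a), and move all factors in $A'$ to the right. We get
$$x_1y_1=z_1y_2x_2,\qquad x_i\in U_1,\quad y_i\in U_4,\quad z_1\in U_3,\quad x_1\ne1,\quad y_1\ne1.$$
The quotient of the group $U_1U_2U_3U_4$ by $U_2U_3$ is $U_1\times U_4$. So $x_2=x_1$ and $y_2=y_1$, and hence $x_1y_1x_1^{-1}\in U_3U_4$.

The rank one Bruhat decomposition gives $x_1=uwu'$, where $u,u'\in U_5$ and $w$ represents the reflection exchanging $R_1$ and $R_5$. The group $U_5$ commutes with $U_4$ and normalizes $U_3U_4$. Therefore $wy_1w^{-1}\in U_3U_4$. But $wU_4w^{-1}=U_2$, which meets $U_3U_4$ trivially. So $y_1=1$, a contradiction. ∎

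*Proof of Proposition 4.1.* If $w(Y)\le w(X)$, then $X$ and $Y$ have the same walls, so $C=C'$. An interior vector of a Weyl chamber has positive inner product with every nonzero vector of that chamber. This settles the case $w(Y)\le w(X)$, which includes $r=1$. From now on $X$ is irreducible.

**Rank two.** The sector $C$ is a union of chambers of $Y$. Let $\theta$ be its angle. If $\theta\le90^\circ$ we are done, because $\rho$ is interior to $C$.

The space $X$ has at least three walls, so $w(Y)\in\{3,4,6\}$ and $180^\circ-\theta\ge2\cdot180^\circ/w(Y)$. The only remaining case is therefore $w(Y)=6$ and $\theta=120^\circ$. Then $X$ has exactly three walls, so it has type $A_2$. Its third wall is perpendicular to the bisector of $C$.

For each of the two inner products, consider the reflection in the corresponding bisector of $C$. Both reflections exchange the boundary rays of $C$ and preserve the third wall. Their product preserves three lines and the sector $C$, and has determinant one, so it is the identity. The vector $\rho$ is fixed by the reflection for $X$, hence also by the one for $Y$. So $\rho$ makes an angle of at most $60^\circ$ with every vector of $C$.

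**Rank at least three.** Two roots of $X$ that are neither proportional nor $X$-orthogonal span a plane containing at least three root lines. The corresponding roots of $Y$ therefore lie in one irreducible component. Hence $\Sigma'$ is irreducible, and so it contains no subsystem of type $G_2$. Consequently a plane with at least three root lines of $Y$ contains either three lines spaced by $60^\circ$ or four lines spaced by $45^\circ$.

If the two inner products are proportional, the conclusion follows from the definition of $\rho$ and from $C'\subset C$. We show that there is only one other possibility.

Suppose $\Sigma$ has type $B_r$, $C_r$, $BC_r$ or $F_4$. For some $X$-orthonormal basis $(e_i)$ of $\mathfrak a^*$, the lines through $e_i$, $e_i+e_j$, $e_j$, $e_j-e_i$ are root lines, in this cyclic order. They must be spaced by $45^\circ$. So the $e_i$ are orthogonal and of equal length, and the inner products are proportional.

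Suppose $\Sigma$ has type $A$, $D$ or $E$. If $\alpha,\alpha',\alpha+\alpha'\in\Sigma^+$, then by Lemma 4.2 the angle between $\alpha$ and $\alpha'$ is $120^\circ$ or $90^\circ$, and $\alpha+\alpha'$ bisects it. Thus
$$\|\alpha\|=\|\alpha'\|,\qquad\|\alpha+\alpha'\|^2\in\{\|\alpha\|^2,\,2\|\alpha\|^2\}.$$
The Dynkin diagram is connected, so all simple roots have the same length. Rescale so that its square is $2$. Every positive root except the highest can be added to some simple root to give a root, so it too has squared length $2$. The highest root has squared length $2$ or $4$.

The sum of the simple roots along a path in the Dynkin diagram is a root. By induction on the length of the path, the lengths of these sums determine the Gram matrix $\Gamma$ of the simple roots. The highest root is such a sum only in type $A$. So the inner products are proportional, unless $\Sigma=A_r$ and the highest root has squared length $4$.

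In that last case, number the simple roots $\alpha_1,\dots,\alpha_r$ along the diagram. Then
$$\Gamma_{ii}=2,\qquad\Gamma_{i,i+1}=\Gamma_{i+1,i}=-1,\qquad\Gamma_{1r}=\Gamma_{r1}=1,$$
and all other entries vanish. Put $c_i=i(r+1-i)-r/2$. Then $2c_i-c_{i-1}-c_{i+1}=2$, $c_0=-c_r$ and $c_{r+1}=-c_1$. Hence $\sum_{i=1}^r\Gamma_{ji}c_i=2$ for every $j$.

In type $A_r$ all multiplicities are equal, so the numbers $\alpha_j(\rho)$ are equal and positive. It follows that $\langle\rho,\cdot\rangle_Y$ is a positive multiple of $\sum_{i=1}^rc_i\alpha_i$. Since $c_i\ge r/2$ for $1\le i\le r$, this form is positive on $C\setminus\{0\}$. ∎

## 5. From mean drift to uniform drift

**Proposition 5.1.** *Under the hypotheses of Theorem A, there is $\ell=\ell(X,Y,L,M)$ such that*
$$\int b\circ f\,d\sigma_{x,\ell}\ \ge\ b(f(x))+1 \tag{5.1}$$
*for all $f\in\mathcal F$, all $x\in X$ and all Busemann functions $b$ of $Y$.*

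*Proof.* For a unit vector $\xi\in C'$, the function $\nu\mapsto\langle T_\nu\rho,\xi\rangle$ is continuous and affine on the compact convex set of invariant probability measures. It attains its minimum at an extreme point, so it is positive by Proposition 4.1. By compactness, there is $\delta>0$ such that $\langle T_\nu\rho,\xi\rangle\ge2\delta$ for all such $\nu$ and $\xi$.

Fix a smooth compactly supported probability density $\chi$ on $X$. Define a continuous function by
$$\Phi(\omega,\xi)=\int_X(b_\xi\circ\omega)\,\Delta\chi .$$
By (3.1), (S1) and integration by parts, every invariant $\nu$ satisfies
$$\int\Phi(\omega,\xi)\,d\nu(\omega)=-\int_X\langle\xi,T_\nu\pi\rangle\,\Delta\chi=\langle\xi,T_\nu\rho\rangle\ge2\delta .$$

Let $\mu_j$ be the normalized right Haar measures on a right Følner sequence of compact subsets of $S$. For some $j$,
$$\int_S\Phi(\omega\cdot g,\xi)\,d\mu_j(g)\ge\delta\qquad\text{for all }\omega\text{ and }\xi. \tag{5.2}$$
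Indeed, otherwise choose a counterexample $(\omega_j,\xi_j)$ for each $j$. Along a subsequence, $\xi_j$ converges and the images of $\mu_j$ under $g\mapsto\omega_j\cdot g$ converge to an invariant measure. This contradicts the previous inequality.

Put $\psi_0(z)=\int\chi(g^{-1}z)\,d\mu_j(g)$. This is again a smooth compactly supported probability density. The functions $b_\xi((\omega\cdot g)(z))$ and $b_\xi(\omega(gz))$ of $z$ differ by a constant. By (S3), every $b\circ f$ differs by a constant from some $b_\xi\circ\omega$. So (5.2) says that
$$\int_X(b\circ f)\,\Delta\psi_0\ge\delta\qquad\text{for all }f\in\mathcal F\text{ and all }b. \tag{5.3}$$

Since $\mathcal F$ is invariant under isometries, (5.3) persists when we average $\psi_0$ over the stabilizer of $1$ in $\operatorname{Isom}(X)$. After this averaging, there is a smooth isometry-invariant kernel $\psi$ on $X\times X$ with $\psi(1,\cdot)=\psi_0$. Every isometry-invariant kernel is symmetric, because any two points are exchanged by a geodesic symmetry. Applying this to $\psi$ and to $\Delta_x\psi$ gives $\Delta_x\psi=\Delta_z\psi$.

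Now let $u(x)=\int\psi(x,z)\,b(f(z))\,dz$. Applying (5.3) to the maps $f\circ g$ with $g\in S$ gives $\Delta u\ge\delta$ everywhere. Also $|u-b\circ f|\le LR_0$, where $\psi_0$ is supported in $B(1,R_0)$. By (2.1), inequality (5.1) holds as soon as $\delta(\ell-1)/c_X\ge2LR_0+1$. ∎

## 6. Proof of Theorem A

This section follows [BH2, §§3–5]. The energy estimate and the use of a four-point inequality in place of angles are adapted from [RS].

### Existence

By (H1), we may assume that $f\in\mathcal F$ is smooth with bounded first and second derivatives. Let $\ell$ be given by Proposition 5.1. Let $h=h_R$ be the harmonic map on $B_R=B(1,R)$ that equals $f$ on $\partial B_R$. Choose $x\in B_R$ at which $d(h,f)$ attains its maximum $D$, and put $p=f(x)$ and $q=h(x)$.

We bound $D$ independently of $R$. We may assume $D\ge1$. The constants $c_i$ below do not depend on $R$.

*Boundary estimate.* Let $b$ be the Busemann function of the ray from $q$ through $p$, so that $b(q)-b(p)=D$. By (S3), $|\Delta(b\circ f)|\le c_1$. By (S4) and (H3), the function
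$$b\circ h-b\circ f-\frac{c_1}{a}\big(R-d(1,\cdot)\big)$$
is subharmonic. It vanishes on $\partial B_R$, so $D\le(c_1/a)\,d(x,\partial B_R)$. We may therefore assume that $d(x,\partial B_R)>\ell+2$.

*Oscillation of $h$.* The function $d(p,h)^2$ equals $D^2$ at $x$. It is at most $(D+L(\ell+2))^2$ on $B(x,\ell+2)$, and its Laplacian is at least $2|dh|^2$. The Green function of this ball with pole $x$ is bounded below on $B(x,\ell+1)$. Green's formula therefore gives
$$\int_{B(x,\ell+1)}|dh|^2\le c_2D.$$
By (H3), it follows that $d(q,h(z))\le c_3\sqrt D$ whenever $d(x,z)\le\ell$.

*Interior estimate.* The quadrilateral inequality for CAT(0) spaces [Re] states that
$$d(p,h(z))^2+d(q,f(z))^2\le d(p,q)^2+d(f(z),h(z))^2+2\,d(p,f(z))\,d(q,h(z)).$$
For $d(x,z)=\ell$, the right side is at most $2D^2+2c_4\sqrt D$. Using $s^2\ge2Ds-D^2$ for both terms on the left, we get
$$\big(d(p,h(z))-D\big)+\big(d(q,f(z))-D\big)\le c_4/\sqrt D. \tag{6.1}$$

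Integrate (6.1) against $\sigma_{x,\ell}$. The first term is subharmonic in $z$ and vanishes at $x$, so its integral is nonnegative. Let $b'$ be the Busemann function of the ray from $p$ through $q$. The second term is at least $b'(f(z))-b'(p)$, so its integral is at least $1$ by (5.1). Hence $D\le c_4^2$.

By (H4), some sequence $h_{R_j}$ with $R_j\to\infty$ converges to a harmonic map within bounded distance of $f$.

### Uniqueness

Let $h_0,h_1$ be harmonic maps within bounded distance of $f$, and suppose that $D_0=\sup d(h_0,h_1)>0$. Both maps are Lipschitz by (H4). After enlarging $L$ and $M$, both belong to $\mathcal F$.

Choose $g_j\in S$ with $d(h_0(g_j),h_1(g_j))\to D_0$. Along a subsequence, the maps $x\mapsto h_0(g_j)^{-1}h_i(g_jx)$ converge to harmonic maps $k_i\in\mathcal F$, for $i=0,1$. The function $d(k_0,k_1)$ attains its maximum $D_0$ at the point $1$.

Let $\gamma_x:\mathbb R\to Y$ be the geodesic with $\gamma_x(0)=k_0(x)$ and $\gamma_x(1)=k_1(x)$. Differentiating in $x$ along an orthonormal basis gives Jacobi fields $J_i$ along $\gamma_x$. Since $k_0$ and $k_1$ are harmonic, the second variation formula reads
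$$\tfrac12\Delta\, d(k_0,k_1)^2=\sum_i\int_0^1\Big(|J_i'|^2-\langle R(J_i,\dot\gamma_x)\dot\gamma_x,J_i\rangle\Big)dt\ \ge\ \sum_i\int_0^1|J_i'|^2\,dt.$$
By the strong maximum principle, $d(k_0,k_1)$ is constant. So each $J_i$ is parallel on $[0,1]$, and hence on $\mathbb R$ by analyticity.

Thus $x\mapsto\gamma_x(t)$ is $L$-Lipschitz for every $t\in\mathbb R$, and all the geodesics $\gamma_x$ have the same two endpoints at infinity. Let $b_+$ and $b_-$ be the Busemann functions of these endpoints. Their gradients are opposite at every point $k_0(x)$, so $(b_++b_-)\circ k_0$ is constant. Adding the inequalities (5.1) for $b_+\circ k_0$ and $b_-\circ k_0$ gives $0\ge2$. This contradiction proves Theorem A. ∎

## 7. Proof of Theorem B

We compose an $AN$-map, of the kind constructed in [FW] and [BN], with a quasi-isometry of one factor whose boundary map is very singular.

**Step 1: commuting roots.** We find a basis $\beta_1,\dots,\beta_r$ of $(\mathfrak a')^*$ consisting of roots, not pairwise orthogonal, such that no sum $\beta_i+\beta_j$ with $i\ne j$ is a root.

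Work in one irreducible component, with highest root $\theta$. The level $\langle\beta,\theta^\vee\rangle$ of a root $\beta$ lies in $\{0,\pm1,\pm2\}$, and only $\theta$ has level $2$. The span of the roots of nonzero level is preserved by every root reflection, so by irreducibility it is the span of the whole component. We can therefore complete $\theta$ to a basis using roots of level $1$.

If a sum of two distinct basis elements were a root, it would be $\theta$, which linear independence forbids. Take the union of these bases over all components. Some component has rank at least two, so the resulting basis is not orthogonal.

**Step 2: an $AN$-map.** The Gram matrix $\Gamma$ of the $\beta_i$ has nonnegative entries, because two independent roots at an obtuse angle sum to a root. It is not diagonal, so $\Gamma^{-1}$ has a negative entry. After renumbering, there is therefore a unit vector $\xi\in\mathfrak a'$, lying on no wall, such that
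$$\beta_i(\xi)>0\ \text{ for all }i,\qquad\langle\xi,\cdot\rangle=\sum_ic_i\beta_i,\qquad c_1<0.$$
Choose the Iwasawa decomposition of $Y$ for which $\xi\in C'$. Then the $\beta_i$ are positive roots.

Choose nonzero vectors $Z_i\in\mathfrak g'_{\beta_i}$. They commute. In upper half-plane coordinates $(x_i,y_i)$ on the factors of $X$, define
$$\iota\big((x_i,y_i)_i\big)=\exp\Big(\sum_ix_iZ_i\Big)\exp v,\qquad\text{where }\beta_i(v)=\log y_i .$$
This is an injective homomorphism $S\to S'$. By (S2), applied in both groups, it is a quasi-isometric embedding. Moreover
$$b_\xi\circ\iota=-\sum_ic_i\log y_i .$$

**Step 3: a quasi-isometry of $\mathbb H^2$.** Fix $0<p<1/3$. Let $\mu$ be the $1$-periodic measure on $\mathbb R$ that gives mass $1$ to $[0,1]$ and splits the mass of each triadic interval among its thirds in the proportions $p,\,1-2p,\,p$. Adjacent triadic intervals of the same length have mass ratio at most $(1-2p)/p$. So $\mu$ is doubling, and its primitive $F$ is quasisymmetric.

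The Beurling–Ahlfors extension $\Theta$ of $F$ is bi-Lipschitz for the hyperbolic metric [A, Chapter IV]. It satisfies
$$\operatorname{Im}\Theta(x+iy)=\frac1{2y}\int_0^y\big(F(x+t)-F(x-t)\big)\,dt\le\mu([x-y,x+y]).$$
Let $I_n(x)$ be the triadic interval of length $3^{-n}$ containing $x$. For $3^{-n-1}<y\le3^{-n}$, the right side is at most a constant times $\mu(I_n(x))$. The mean of $\log\mu(I_n(x))$ over a period is $-\lambda n\log3$, where
$$\lambda=-\frac{\log\big(p^2(1-2p)\big)}{3\log3}\ge1 .$$
For $y\ge1$ we have $\mu([x-y,x+y])\le3y$. Hence, for all $x$ and $y$,
$$\int_0^1\log\operatorname{Im}\Theta(x+s+iy)\,ds\le\lambda\log y+O(1). \tag{7.1}$$
Note that $\lambda\to\infty$ as $p\to0$.

**Step 4: there is no harmonic map.** Let $-\kappa_i$ be the curvature of the $i$-th factor, so that $\Delta\log y_i=-\kappa_i$. Put
$$V=|c_1|\lambda\log y_1-\sum_{i\ge2}c_i\log y_i.$$
Choose $p$ so small that the constant $\Delta V=-|c_1|\lambda\kappa_1+\sum_{i\ge2}c_i\kappa_i$ is negative.

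The map $f=\iota\circ(\Theta\times\mathrm{id}\times\dots\times\mathrm{id})$ is a quasi-isometric embedding. Suppose that a harmonic map $h$ lies within bounded distance of $f$. Let $u$ be the average of $b_\xi\circ h$ over the translations $x_1\mapsto x_1+s$ with $0\le s\le1$. Then $u$ is subharmonic, and $u\le V+O(1)$ by (7.1).

So $u-V$ is bounded above, while $\Delta(u-V)\ge-\Delta V>0$. This contradicts (2.1). ∎

**Remark 7.1 (unequal ranks).** Let $X_n=\mathrm{SL}_n(\mathbb R)/\mathrm{SO}(n)$ with $n\ge2$. The space $X_{n+1}$ contains a totally geodesic copy of $X_n\times\mathbb R$. Some Busemann function $b$ of $X_{n+1}$ restricts on it to the $\mathbb R$-coordinate. The map $f(x)=(x,\langle\rho,\pi(x)\rangle)$ is a quasi-isometric embedding $X_n\to X_{n+1}$ with $\Delta(b\circ f)=-\|\rho\|^2$. If $h$ were harmonic and within bounded distance of $f$, then $b\circ h-b\circ f$ would contradict (2.1).
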